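# Robustly Transitive Energy Levels in Euclidean Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 70$ we construct a $C^2$-open set of Hamiltonians on $\mathbb R^{2n}$ having a compact regular energy level on which the flow is partially hyperbolic and accessible. On these levels almost every orbit is dense, no closed orbit is elliptic, and the metric entropy is positive. In dimension four, partially hyperbolic levels are the Anosov levels asked about by Herman and recently found by Beiner. We know of no earlier example in a Euclidean space of higher dimension. The main tool is a flexibility theorem for the symplectic pairing of two non-integrable vector fields.

## 1. Introduction

Let $Y$ be a compact regular level of a smooth function on $\mathbb R^{2n}$. Up to parametrization, the Hamiltonian flow on $Y$ depends only on $Y$. Herman [Her] asked in 1998 whether this flow can be Anosov. Beiner [Bei] settled the case $n=2$. Non-orientable Anosov flows occur around Givental's Lagrangian surfaces, while embedded contact homology excludes oriented ones. For $n\ge3$ he points out that neither Anosov geodesic flows nor suspensions can occur, and he expects a negative answer.

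Anosov levels are of interest because they stay transitive, and stay free of elliptic orbits, under all $C^2$-small perturbations. In higher dimensions these two phenomena are governed by partial hyperbolicity. Building on Newhouse [New] and Saghin–Xia [SX], Bessa–Rocha–Torres [BRT] prove that a robustly transitive level is partially hyperbolic. They also prove that a level far from partial hyperbolicity acquires an elliptic orbit after a $C^2$-small perturbation. This leads to the following form of Herman's question.

**Question 1.1.** For $n\ge 3$, can a compact regular level in $\mathbb R^{2n}$ be partially hyperbolic? Can it be robustly transitive?

We show that both answers are yes for all large $n$.

### 1.1. Statement of main results

#### 1.1.1. Partially hyperbolic levels

**Definition 1.2.** A flow on a closed manifold $Y$ is *partially hyperbolic* if it has an invariant dominated splitting $TY=E^s\oplus E^c\oplus E^u$ with $E^s\ne0$ uniformly contracted and $E^u\neq0$ uniformly expanded. It is *accessible* if any two points are joined by a finite chain of arcs in strong stable and strong unstable leaves.

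**Theorem 1.3.** *For every $n\ge70$ there is a non-empty $C^2$-open set of smooth proper functions $K:\mathbb R^{2n}\to\mathbb R$ such that $K^{-1}(0)$ is a non-empty connected regular level whose Hamiltonian flow is partially hyperbolic, with $\dim E^s=\dim E^u=1$, and accessible.*

#### 1.1.2. Dense orbits and elliptic orbits

A closed orbit is *elliptic* if all its Floquet multipliers have modulus one.

**Corollary 1.4.** *Every symplectic manifold of dimension at least $140$ contains a non-empty $C^2$-open set of smooth closed hypersurfaces on which:*

1. *almost every characteristic is dense;*
2. *no closed characteristic is elliptic;*
3. *the Liouville measure has positive metric entropy.*

The existence of a dense orbit on an energy level is the classical quasi-ergodic hypothesis. It therefore holds, on an interval of energies, for an open set of Hamiltonians on $\mathbb R^{2n}$. The closest earlier results are of a different kind. Bessa–Ferreira–Rocha–Varandas [BFRV] obtain transitivity on almost every level for a residual set of $C^2$ functions. Nassiri–Pujals [NP] construct large robustly transitive invariant sets in Hamiltonian systems.

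#### 1.1.3. Flexibility of pairs of vector fields

Let $(N,\omega)$ be a closed symplectic manifold.

**Definition 1.5.** A nowhere vanishing vector field $v$ is *rich* if the form $\alpha=\omega(\cdot,v)$ satisfies
$$\operatorname{rank}\,(d\alpha-c\,\omega)|_{\ker\alpha}\ge8\quad\text{at every point, for every }c\in\mathbb R .$$
A pair $(v,v')$ is *framed* if there are $1$-forms $\mathbf a,\mathbf b$, with $\omega$-orthogonal dual vector fields, such that
$$\mathbf a(v)=\mathbf b(v')=1,\qquad \mathbf a(v')=\mathbf b(v)=0 .$$
For families of vector fields we require $\mathbf a,\mathbf b$ to depend smoothly on the parameter.

Richness is an open condition and is preserved by symplectomorphisms. For a symplectomorphism $h$ put
$$\Phi_h(x)=\omega\big(Dh\,v(x),\,v'(h(x))\big).$$

**Theorem 1.6.** *Let $(v,v')$ be a framed family of pairs of rich vector fields, parametrized by a manifold $Q$. Let $\chi:Q\to[0,\infty)$ be smooth with compact support, and let $\eta>0$. There is a smooth family of Hamiltonian isotopies, trivial outside any given neighbourhood of $\operatorname{supp}\chi$, whose time-one maps satisfy*
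$$\Phi_h\ge\Phi_{\mathrm{id}}+\chi-\eta .$$

Some non-integrability is necessary. If $v$ and $v'$ are Hamiltonian, then $\Phi_h\circ h^{-1}$ is a Poisson bracket and has mean zero.

### Outline

Section 2 collects background and constructs a symplectic nilmanifold $N$. In Section 3 we first prove Theorem 1.6 by rapid oscillations, in the spirit of Nash–Gromov convex integration. We use it to join the identity to strongly hyperbolic Hamiltonian maps. The principle that such maps can be composed across a transversality condition is taken from Bonatti–Gogolev–Hammerlindl–Potrie [BGHP].

We then build a partially hyperbolic skew product with fibre $N$ over an arbitrary non-singular flow, and reproduce it at a small scale on a hypersurface. Accessibility comes from the method of Dolgopyat–Wilkinson [DW]. Section 4 lists what remains open.

## 2. Background on partial hyperbolicity and nilmanifolds

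### 2.1. Conventions

We set $\iota_{X_f}\omega=df$ and $\{f,g\}=df(X_g)$. For $\alpha=\omega(\cdot,v)$ we have $\alpha(X_f)=vf$, and therefore
$$v\{f,g\}=d\alpha(X_f,X_g)+\{vf,g\}+\{f,vg\}.\tag{2.1}$$

We use the following standard facts [BDV, Pes].

- A uniformly contracted cone field gives a dominated splitting.
- An invariant line bundle that dominates the quotient bundle has an invariant complement.
- Partially hyperbolic splittings persist and vary continuously, for $C^1$-close flows and nearby compact invariant sets.
- The strong foliations of a smooth partially hyperbolic flow are absolutely continuous.

### 2.2. A symplectic nilmanifold

Fix $n\ge70$ and a multiple $d$ of $4$ with $n-5\le d\le n-2$. Then $d\ge68$.

**Lemma 2.1.** *There are a simply connected nilpotent Lie group $G$ of dimension $d$, a left-invariant symplectic form $\omega$, a cocompact lattice $\Gamma$, commuting automorphisms $A$ and $\delta_q$ $(q\in\mathbb N)$, and left-invariant vector fields $u,s$ with the following properties.*

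1. *The class of $\omega$ on $\Gamma\backslash G$ is integral. We have $\delta_q\Gamma\subset\Gamma$ and $\delta_q^*\omega=q^4\omega$. The map $\delta_q$ acts as $q^i$ on $\mathfrak g_i$, for a grading $\mathfrak g=\mathfrak g_1\oplus\mathfrak g_2\oplus\mathfrak g_3$.*
2. *The map $A$ is symplectic and diagonalizable, and $A^{\pm1}\delta_4\Gamma\subset\Gamma$. We have $Au=4u$, $As=s/4$ and $\omega(u,s)=1$. All other eigenvalues lie in $[1/2,2]$.*
3. *The fields $u$ and $s$ are rich.*

*Proof.* Let $\mathfrak h=\bigoplus_{i<j}\mathfrak h_{ij}$ be the $33$-dimensional algebra of strictly block upper triangular matrices with block sizes $(1,4,1,4)$. Let $\Delta$ be the derivation equal to $j-i$ on $\mathfrak h_{ij}$. On $\mathfrak h\ltimes\mathfrak h^*$ put
$$\omega\big((x,\xi),(x',\xi')\big)=\xi'(\Delta x)-\xi(\Delta x').$$
This form is non-degenerate, and it is closed because $\Delta$ is a derivation. Let $\mathfrak g$ be the sum of this algebra with the abelian symplectic algebra $\mathbb R^{d-66}$. Give $\mathfrak h_{ij}$ degree $j-i$, its dual degree $4-(j-i)$, and the abelian summand degree $2$.

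Let $A$ act on $\mathfrak h$ by conjugation with $\operatorname{diag}(2,I_4,\frac12,I_4)$, dually on $\mathfrak h^*$, and trivially on the rest. Let $\Gamma$ be the exponential of $12$ times the integer span of the standard basis. The Baker–Campbell–Hausdorff formula shows that $\Gamma$ is a lattice. The class of $\omega$ is rational, and we scale it to be integral. Choose $u\in\mathfrak h_{13}$ and $s\in\mathfrak h_{13}^*$ with $\omega(u,s)=1$. Properties 1 and 2 follow.

The differential of $\omega(\cdot,s)$ pairs $\mathfrak h_{12}$ with $\mathfrak h_{23}$. The differential of $\omega(\cdot,u)$ pairs $\mathfrak h_{34}$ with $\mathfrak h_{14}^*$. In both cases $d\alpha|_{\ker\alpha}$ has rank $8$. For $c\neq0$, the rank of $(d\alpha-c\omega)|_{\ker\alpha}$ is at least $d-10\ge8$. ∎

An object on $G$ is *periodic* if it is invariant under left translation by $\delta_m\Gamma$ for some $m$. For a family, one $m$ must work on each compact set of parameters. Conjugation by $A^{\pm1}$ preserves periodicity. A *Hamiltonian map* of $G$ will always mean one generated by a periodic Hamiltonian.

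We trivialize $TG$ by left translations. Since $4\mid d$, we can fix an inner product and an orthogonal quaternionic structure $\mathsf I,\mathsf J,\mathsf K$ on $\mathfrak g$ with $\omega=\langle\mathsf J\cdot,\cdot\rangle$, $|u|=1$ and $s=\mathsf Ju$.

### 2.3. An embedding

Let $N=\delta_m\Gamma\backslash G$. Let $\pi:P\to N$ be a circle bundle with a connection form $\lambda$ such that $d\lambda=\pi^*\omega$. Put $k=n-1-d/2$ and
$$M=P\times(1,3)_\rho\times\mathbb C^k,\qquad \Omega=d(\rho\lambda)+\omega_{\rm std}.$$

**Lemma 2.2.** *A neighbourhood of $P\times\{2\}\times\{0\}$ in $M$ embeds symplectically in $\mathbb R^{2n}$.*

*Proof.* We use Gromov's theorem [EM, Theorem 12.1.1]. It says that an open exact symplectic manifold $V$ with $\dim V<2n$ embeds symplectically in $\mathbb R^{2n}$, provided it has a smooth embedding whose differential is homotopic, through fibrewise injective maps, to a fibrewise symplectic one.

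Take $V=P\times(1,3)$. Its symplectic tangent bundle is trivial, and it embeds smoothly by Whitney's theorem. The Stiefel manifold of $(d+2)$-frames in $\mathbb R^{2n}$ is $(d+1)$-connected, so the required homotopy exists. The symplectic normal bundle of the resulting embedding is stably trivial, with real rank $2k>\dim P$. Hence it is trivial, and the symplectic neighbourhood theorem applies. ∎

## 3. Proofs of the main theorems

### 3.1. Proof of Theorem 1.6

We solve a model problem, transplant the solution to a chart, and then globalize.

Fix real numbers $\beta,\beta'$ and put $\kappa=\beta a+\beta'b$. A function $F(a,b,p)$, with $p\in\mathbb R^2$, defines for each $(a,b)$ the system
$$\dot p=\kappa\,(F_{p_2},-F_{p_1}),\qquad \dot\zeta=(F_{p_1},F_{p_2}),\qquad\zeta(0)=0.\tag{3.1}$$
Write $\mathsf D$ for the derivative in $a$ at fixed $b$ and fixed initial point $p(0)$. Define
$$\mathcal G[F]=\int_0^1\Big(\mathsf D\big[F_b(a,b,p(t))\big]+\beta'\big(\dot\zeta_1\,\mathsf D\zeta_2-\dot\zeta_2\,\mathsf D\zeta_1\big)\Big)\,dt .$$
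Let $\square_r=\{\max(|a|,|b|)\le r\}$.

**Lemma 3.1.** *Let $(\beta,\beta')$ range over a compact subset of $(\mathbb R\setminus0)^2$, and let $\gamma\in[0,1]$. For each small $\varepsilon>0$ there is a function $F$, periodic in $p$ and supported over $\square_{1/6}$, with*
$$\mathcal G[F]\ge\gamma^3\varepsilon^{12}\,\mathbf 1_{\square_{1/7}}-O(\varepsilon^{13})$$
*uniformly. It depends smoothly on $(\beta,\beta',\gamma)$ and vanishes when $\gamma=0$.*

*Proof.* Choose a smooth $1$-periodic function $w\ge-1$ of mean zero with $\int w^3>1+3\int w^2$. It suffices that $w+1$ be a narrow bump. Then
$$m(\vartheta)=\int\big(w(\vartheta)+w(\vartheta')\big)^3d\vartheta'=w(\vartheta)^3+3w(\vartheta)\!\int\! w^2+\int\! w^3>0 .$$
Let $f$ be a primitive of $w$. There is a doubly periodic function $S$ with
$$\partial_1\partial_2S+\big(w(\vartheta_1)+w(\vartheta_2)\big)^3=\frac{m(\vartheta_1)m(\vartheta_2)}{\int m}\ge m_0>0,\tag{3.2}$$
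because the prescribed value of $\partial_1\partial_2S$ has mean zero in each variable.

Choose bumps $e_0,e_1,e_2\ge0$ of equal integral, supported in $[-0.15,0.15]$, $(0.15,\frac16)$ and $(-\frac16,-0.15)$ respectively, with $e_0>0$ on $[-\frac17,\frac17]$. For $i=1,2$ there is a function $k_i$ supported in $\square_{1/6}$ with
$$\partial_a\partial_bk_i=(e_0-e_i)(a)\,(e_0-e_i)(b).$$
The sets where these two functions are negative have disjoint closures.

Put $g_1=\cos$, $g_2=\sin$ and $q_i=-\beta\beta'g_i''(p_2)/6$. Scale the bumps so that $\sum q_i^4\,\partial_a\partial_bk_i\ge1$ on $\square_{1/7}$. Then choose $\chi_i(a,b)\ge0$, with disjoint supports in $\square_{1/6}$, such that $\partial_a\partial_bk_i+m_0\chi_i^3\ge0$. Define
$$F=\varepsilon^{15}(\Xi_1+\Xi_2)+\varepsilon^{12}k,\qquad k=\gamma^3\sum_iq_i^4k_i,$$
$$\Xi_i=\gamma q_i\chi_i\big(f(\vartheta_1)+f(\vartheta_2)\big)+\varepsilon\gamma^3q_i^4\chi_i^3\,S(\vartheta_1,\vartheta_2).$$
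In $\Xi_i$ the phases are
$$\theta=p_1+g_i(p_2),\qquad\vartheta_1=\varepsilon^{-11}\theta+\varepsilon^{-2}b,\qquad\vartheta_2=\varepsilon^{-11}\theta+\varepsilon^{-2}a .$$

Near a given $(a,b)$ at most one $\Xi_i$ is non-zero, so we drop the index. Use the coordinates $\theta$ and $r=p_2$ on the $p$-plane. Regard $\Xi$ as a function of $(\vartheta_1,\vartheta_2,a,b,r)$, with derivatives bounded independently of $\varepsilon$. System (3.1) becomes
$$\dot\theta=\kappa F_r,\qquad\dot r=-\kappa F_\theta,\qquad\dot\zeta=(F_\theta,\ g'(r)F_\theta+F_r),$$
where $F_\theta=\varepsilon^4(\partial_1+\partial_2)\Xi$ and $F_r=\varepsilon^{15}\Xi_r+\varepsilon^{12}k_r$. In unit time the phases move by $O(\varepsilon)$ and $r$ moves by $O(\varepsilon^4)$.

We have $\mathsf D\vartheta_2=\mathsf D\vartheta_1+\varepsilon^{-2}$. Differentiating the system and applying Gronwall's inequality gives
$$\mathsf D\vartheta_1=O(\varepsilon),\qquad \mathsf Dr,\ \mathsf D\zeta_1=O(\varepsilon^2),\qquad\mathsf DF_r=O(\varepsilon^{12}).$$
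Since $F_b=\varepsilon^{13}\partial_1\Xi+\varepsilon^{15}\Xi_b+\varepsilon^{12}k_b$, it follows that
$$\mathsf DF_b=\varepsilon^{11}\partial_1\partial_2\Xi+\varepsilon^{12}k_{ab}+O(\varepsilon^{13})=\varepsilon^{12}\big(\gamma^3q^4\chi^3\,\partial_1\partial_2S+k_{ab}\big)+O(\varepsilon^{13}).$$

For the second term of $\mathcal G$, note that $r=r(0)-\kappa\zeta_1$. Hence
$$\zeta_2=Z(\zeta_1,a)+\int_0^tF_r,\qquad Z(\xi,a)=\int_0^\xi g'\big(r(0)-\kappa\xi'\big)\,d\xi' .$$
The two terms containing $Z_\xi$ cancel, leaving
$$\dot\zeta_1\mathsf D\zeta_2-\dot\zeta_2\mathsf D\zeta_1=\dot\zeta_1Z_a(\zeta_1,a)+O(\varepsilon^{14}).$$
Here $Z_a=-\beta g''(r(0))\xi^2/2+O(\xi^3)$. So the second term contributes $q\,\zeta_1(1)^3+O(\varepsilon^{14})$, where
$$\zeta_1(1)=\varepsilon^4\gamma q\chi\big(w(\vartheta_1)+w(\vartheta_2)\big)+O(\varepsilon^5).$$
Adding the two terms and using (3.2) gives
$$\mathcal G[F]\ge\gamma^3\varepsilon^{12}\sum_iq_i^4\big(\partial_a\partial_bk_i+m_0\chi_i^3\big)-O(\varepsilon^{13}).\qquad∎$$

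Write $\alpha=\omega(\cdot,v)$ and $\alpha'=\omega(\cdot,v')$. Differentials and brackets on $N\times Q$ are taken along $N$.

**Lemma 3.2.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Let $a,b,P_1,P_2$ be Poisson commuting functions on an open set $O\subset N\times Q$. Suppose that*
$$B=\begin{pmatrix}da(v)&da(v')\\ db(v)&db(v')\end{pmatrix}$$
*is $\varepsilon_0$-close to the identity. Define the matrix $c$ by requiring $dP_i-c_{i1}da-c_{i2}db$ to annihilate $v$ and $v'$, and let $X_i$ be the vector field dual to this form. Suppose that*
$$\beta=d\alpha(X_1,X_2)\qquad\text{and}\qquad\beta'=d\alpha'(X_1,X_2)$$
*do not vanish. Then for all $C,\eta>0$ and every smooth compactly supported $\gamma:O\to[0,1]$, some Hamiltonian supported in $\operatorname{supp}\gamma$ has a time-one map with $\Phi_h\ge\Phi_{\rm id}+C\gamma^3-\eta$.*

*Proof.* Let $\mathsf L\subset\mathbb R^2$ be the lattice generated by $\mathbb Z^2$ and $(\frac15,\frac25)$. Its points are $\frac25$-separated in the maximum norm. Choose $\psi\ge0$, supported in $[-\frac18,\frac18]$, whose translates by $\frac15\mathbb Z$ sum to one. The function
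$$1-5\sum_{m\in\mathsf L}\psi(a-m_1)\psi(b-m_2)$$
has mean zero in each variable, so it equals $\partial_a\partial_bk_0$ for a $\mathbb Z^2$-periodic $k_0$. It is $1$ off $\mathsf L+\square_{1/8}$, and it is at least $-4$ everywhere.

Fix $\varepsilon$. Put $\mu=20C\varepsilon^{-12}$ and $\ell=\delta^2/\mu$, where $\delta$ will tend to zero. For $m\in\mathsf L$ define
$$\Delta=(a,b)-\ell m,\qquad(\hat a,\hat b)=B^{-1}\Delta/\ell,\qquad p=P-c\Delta,\qquad\hat p=p/(\delta\ell).$$
Take $F$ from Lemma 3.1, with $\beta,\beta',\gamma$ evaluated at the point $x\in O$, and set
$$H=\delta^2\ell\Big(\tfrac1{10}\gamma^3\varepsilon^{12}k_0(a/\ell,b/\ell)+\sum_{m\in\mathsf L}F(\hat a,\hat b,\hat p)\Big).$$

If $\varepsilon_0$ is small, the terms of the sum have disjoint supports. Near any point we can therefore write $H=\delta^2\ell\,\tilde F(\hat a,\hat b,\hat p;x)$, for some $m$ with $|\Delta|\le\ell$. Adding a function of $(a,b)$ to $F$ adds its mixed derivative to $\mathcal G[F]$. Thus, again for small $\varepsilon_0$,
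$$\mathcal G[\tilde F(\cdot\,;x)]\ge\tfrac1{20}\gamma(x)^3\varepsilon^{12}-O(\varepsilon^{13}).\tag{3.3}$$

We now let $\delta\to0$. The brackets among $\ell\hat a,\ell\hat b,p_1,p_2$ are polynomials in $\Delta$, with coefficients smooth in $x$ and no constant term. The functions $vp_i$ and $v'p_i$ are linear in $\Delta$, so their brackets with $p_j$ also vanish at $\Delta=0$. By (2.1),
$$\{p_1,p_2\}=\ell(\beta\hat a+\beta'\hat b)+O(\ell^2).$$
Hamilton's equations therefore read
$$\dot{\hat a},\ \dot{\hat b}=O(\delta),\qquad\dot{\hat p}=(\beta\hat a+\beta'\hat b)(\tilde F_{p_2},-\tilde F_{p_1})+O(\delta),\qquad\dot x=\delta\sum_i\tilde F_{p_i}X_i+O(\delta^2).$$
Similarly, $v'H=\delta^2(\tilde F_b+O(\delta))$.

Treat $\hat a,\hat b,\hat p,x$ as independent variables. All these expressions are smooth in these variables and in $\delta$, and are periodic in $\hat p$. The error terms are therefore uniform in $C^1$. In these variables $\ell v=\partial_{\hat a}+O(\delta)$, with $x$-component $O(\delta^2)$.

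Let $w_t$ be the image of $v$ under the linearized flow. Comparison with (3.1) shows that the $(\hat a,\hat b,\hat p)$-component of $\ell w_t$ is $(1,0,\mathsf Dp)+O(\delta)$. Its $x$-component is $\delta\sum_i\mathsf D\zeta_i\,X_i+O(\delta^2)$. By Cartan's formula,
$$\frac d{dt}\alpha'(w_t)=w_t(v'H)+d\alpha'(X_H,w_t)=\frac{\delta^2}{\ell}\Big(\mathsf D\tilde F_b+\beta'(\dot\zeta_1\mathsf D\zeta_2-\dot\zeta_2\mathsf D\zeta_1)+O(\delta)\Big).$$
Hence $\Phi_h-\Phi_{\rm id}=\mu\,\mathcal G[\tilde F]+O(\delta)$. By (3.3), it suffices to take first $\varepsilon$ and then $\delta$ small. ∎

*Proof of Theorem 1.6.* The common kernel $U$ of $\alpha,\alpha',\mathbf a,\mathbf b$ is symplectic. It has codimension three in $\ker\alpha$ and in $\ker\alpha'$. By richness, neither $d\alpha|_U$ nor $d\alpha'|_U$ is a multiple of $\omega|_U$. So neither vanishes identically on the connected analytic manifold of independent $\omega$-orthogonal pairs in $U$. At every point there are thus $X_1,X_2\in U$ with
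$$\omega(X_1,X_2)=0,\qquad d\alpha(X_1,X_2)\ne0,\qquad d\alpha'(X_1,X_2)\ne0 .$$
On compact sets they can be chosen with uniform bounds.

Cover $N\times\operatorname{supp}\chi$ by $\delta$-balls. We arrange that each doubled ball $B_j$ meets at most $\nu$ others, with $\nu$ independent of $\delta$. Take a partition of unity $\psi_j$ subordinate to the $\delta$-balls, with $i$th derivatives $O(\delta^{-i})$.

At the centre of $B_j$ consider the covectors $\mathbf a,\mathbf b,\iota_{X_1}\omega,\iota_{X_2}\omega$. Extend them linearly, in a Darboux chart from a fixed finite atlas, to commuting functions $a_j,b_j,P_{j1},P_{j2}$. Put $c_j=a_j+b_j$, $\mathbf c=\mathbf a+\mathbf b$ and $\ell=\delta^{3/2}$.

On $B_i\cap B_j$ the function $c_i-c_j$ varies by $O(\delta^2)=o(\ell)$. With $r=1/(100\nu)$, we can therefore choose numbers $e_j$ one at a time so that the sets
$$O_j=\{x\in B_j:\operatorname{dist}(c_j/\ell-e_j,\mathbb Z)<2r\}$$
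are pairwise disjoint. Choose a $1$-periodic function $f$ with $f''\ge1$ off $[-r,r]+\mathbb Z$. Let $g$ be the time-one map of
$$\ell^2\chi\sum_j\psi_j\,f(c_j/\ell-e_j).$$

The Hessian of this function is $\kappa\,\mathbf c\otimes\mathbf c+o(1)$, where $\kappa=\chi\sum\psi_jf''(c_j/\ell-e_j)$. Its flow moves points by $o(\delta)$ and changes the phases $c_j/\ell$ by $o(1)$. The dual vector $X_{\mathbf c}$ satisfies $\mathbf c(X_{\mathbf c})=0$, so
$$Dg=\mathrm{id}+\kappa\,X_{\mathbf c}\otimes\mathbf c+o(1),\qquad\Phi_g=\Phi_{\rm id}+\kappa+o(1).$$
We have $\kappa\ge\chi$ except on compact sets which $g$ maps into the $O_j$.

Up to $o(1)$, the map $Dg$ preserves $da_j,db_j,dP_{j1},dP_{j2}$ and fixes $X_1,X_2$. For small $\delta$, Lemma 3.2 therefore applies to the pair $(g_*v,v')$ on each $O_j$. Apply it with $C$ large and with $\gamma=1$ on the images of the exceptional sets. Since the $O_j$ are disjoint, composing the resulting maps with $g$ proves the theorem. ∎

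### 3.2. Correcting transversality

We return to the group $G$. A *formal map* is a periodic diffeomorphism $g$ together with a periodic map $Dg:G\to\operatorname{Sp}(\mathfrak g)$, which need not be its derivative. Formal maps compose by the chain rule and push vector fields forward.

Our maps will depend on an extra parameter $\sigma\in[0,1]$. It connects a linear model at $\sigma=0$ to the actual map at $\sigma=1$, and so records the homotopical data that later steps need.

A *correction* is a smooth family of formal maps $c_{\sigma,t}$, $t\in[0,1]$, with two properties. It is the identity when $\sigma=0$ or $t=0$. For $\sigma=1$ it is a Hamiltonian isotopy with its true derivative. We write $c$ for $c_{\sigma,1}$.

**Proposition 3.3.** *Let $v$ be $u$ or $s$, and let $Q$ be a manifold of dimension at most $2d+8$. Let $v'$ be a family of periodic nowhere vanishing vector fields over $Q\times[0,1]$ which is rich for $\sigma=1$. Let $R\subset Q$ be closed, and suppose $\omega(v,v')>0$ over*
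$$R'=(R\times[0,1])\cup(Q\times\{0\}).$$
*For every compact $C\subset Q$ there is a family of corrections, compactly supported in $Q\setminus R$, with $\omega(c_*v,v')>0$ over $C\times[0,1]$.*

*Proof.* We work over a compact neighbourhood of $C\times[0,1]$, extending the family slightly in $\sigma$, and on a compact quotient $N$ of $G$.

We first build a chain of families $e_0,\dots,e_l$ of vector fields such that:

1. $\omega(v,e_0)>0$ everywhere, and $\omega(v,e_i)>0$ over $R'$ for all $i$;
2. $e_i$ and $e_{i+1}$ are pointwise independent and $\omega$-orthogonal;
3. every $e_i$ is rich, and $e_l$ is $C^0$-close to $v'$ and equal to it at $\sigma=1$.

The fields $v'_{z,t\sigma}$, for $z\in Q$ and $t\in[0,1]$, form a homotopy ending at $v'$. They pair positively with $v$ when $t=0$ and over $R'$. Fix a small $\eta>0$, and sample this homotopy so finely that consecutive fields $e,e'$ satisfy $|e-e'|\ll\eta^2$. Between them insert
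$$e+\eta\,\mathsf Ie,\qquad e'-\eta\,\mathsf Ie'+f\,\mathsf Ke' .$$
Since $\omega(\mathsf Ie,\mathsf Ke)=-|e|^2$, a unique function $f=O(|e-e'|/\eta)$ makes these two fields orthogonal. This gives 1 and 2.

Skew forms of rank at most $6$ on $\mathbb R^{d-1}$ have codimension $\binom{d-7}2$. Hence non-rich $1$-jets have codimension at least
$$\binom{d-7}2-1>3d+9\ge\dim(N\times Q\times[0,1]).$$
The same holds for $1$-forms constrained to annihilate a given non-vanishing field, because their exterior derivative at a point is still arbitrary. By Thom transversality we perturb $e_l$ to be rich, keeping it fixed at $\sigma=1$. We then work backwards, projecting $e_i$ to the $\omega$-complement of $e_{i+1}$ and perturbing it there. This gives 3.

Suppose inductively that $h$ is a family of Hamiltonian maps, trivial near $R'$, such that $\tilde v=h_*v$ satisfies $\omega(\tilde v,e_i)>0$ near $C\times[0,1]$. Then $\tilde v,e_i,e_{i+1}$ are independent there. Put $\mathbf a=\omega(\cdot,e_i)/\omega(\tilde v,e_i)$, and choose $\mathbf b$ with $\mathbf b(\tilde v)=\mathbf b(e_i)=0$ and $\mathbf b(e_{i+1})=1$. This frames the pair $(\tilde v,e_{i+1})$.

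The pairing $\omega(\tilde v,e_{i+1})$ is already positive near $R'$. Theorem 1.6, with $\chi$ supported away from $R'$, makes it positive over $C\times[0,1]$. After $l$ steps we have $\omega(h_*v,e_l)>0$ there.

Finally put $e=v'+\psi\,(e_l-v')$. Here $\psi$ is a compactly supported cut-off in the parameters that vanishes near $R'$. We take $\psi=1$ on the support of $h$, and on the part of $C\times[0,1]$ outside a small neighbourhood of $R'$. Then still $\omega(h_*v,e)>0$ over $C\times[0,1]$.

Lift the segment from $v'$ to $e$ to a path $\Psi_t$ of symplectic bundle automorphisms, equal to the identity where $e=v'$. Let $h_t$ be the isotopy from the identity to $h$. The required correction is $\Psi_t^{-1}h_t$. ∎

### 3.3. A path to strongly hyperbolic maps

Let $\Pi$ be the projection $\xi\mapsto\omega(\xi,s)u$.

**Lemma 3.4.** *There is a smooth family of formal maps $\Lambda_b$, for $b\ge0$ and $\sigma\in[0,1]$, with $\Lambda_0=\mathrm{id}$ and the following properties.*

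1. *For $\sigma=1$ it is a Hamiltonian isotopy.*
2. *For $\sigma=0$, the vector $D\Lambda_bu$ is a positive multiple of $u$.*
3. *As $b\to\infty$ we have $D\Lambda_b=\Theta_b(\Pi+o(1))$ uniformly, for functions $\Theta_b$ tending uniformly to $+\infty$.*

*Proof.* Let $R_\sigma$ rotate the $(u,s)$-plane by the angle $(1-\sigma)\pi/2$, with $R_0u=s$, and fix its $\omega$-complement. Regard it as a formal map over the identity. Call $h$ *twisting* if $\omega(u,Dh\,u)>0$.

Proposition 3.3, with $v=u$ and $v'=-R_\sigma^{-1}u$, gives a correction $c$ such that $h^0=R_\sigma c$ is twisting. Then $h^1=A^{-1}h^0A$ is twisting too.

Join $h^0$ to $h^1$ in three stages: undo $c$, follow $A^{-t}R_\sigma A^t$, and turn on $A^{-1}cA$. Take this path $W$ constant near its ends. It is Hamiltonian for $\sigma=1$. For $\sigma=0$ its derivative sends $u$ to a positive multiple of $s$. Apply Proposition 3.3 again, with $v'=-(W^{-1})_*u$ and relative to the ends. We obtain a path $h^t$ of twisting maps from $h^0$ to $h^1$.

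The same argument with $v=s$ gives a path $g^t$ with $\omega(Dg^t\,s,s)>0$, from $g^0=R_\sigma^{-1}c'$ to $g^1=Ag^0A^{-1}$. For $\sigma=0$ its derivative sends $s$ to a positive multiple of $u$.

For integers $j\ge0$ and $t\in[0,1]$ set
$$\Lambda_{1+j+t}=(A^jg^tA^{-j})(A^{-j}h^tA^j).$$
These pieces fit together smoothly. On $[0,1]$, join the identity to $\Lambda_1=R_\sigma^{-1}c'R_\sigma c$ using the isotopies of $c$ and $c'$. Property 2 is immediate. Property 1 holds because a smooth path of Hamiltonian maps of a closed manifold is a Hamiltonian isotopy.

Let $\Pi'\xi=\omega(u,\xi)s$. By Lemma 2.1, $A^j=4^j(\Pi+O(2^{-j}))$ and $A^{-j}=4^j(\Pi'+O(2^{-j}))$. Hence
$$D\Lambda_{1+j+t}=256^j\Big(\omega(Dg^t\,s,s)\,\omega(u,Dh^t\,u)\,\Pi+O(2^{-j})\Big).$$
By compactness, the coefficient of $\Pi$ is bounded below by a positive constant. ∎

### 3.4. Skew products over an arbitrary flow

A closed hypersurface in $\mathbb R^{2n}$ has no global cross-section. We must therefore switch the maps $\Lambda_b$ off near the edges of local sections, and repair the transversality that is lost there.

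**Proposition 3.5.** *Let $X$ be a nowhere vanishing vector field on a closed manifold $Y$ of dimension at most $2n-1$, and let $C>0$. There are a quotient $N=\delta_m\Gamma\backslash G$ and a function $H:N\times Y\to\mathbb R$ such that the flow*
$$\dot x=X_{H(\cdot,y)}(x),\qquad\dot y=X(y)$$
*has invariant line bundles $E^u,E^s\subset TN$ with the following properties. The bundle $E^u$ dominates $TN/E^u$ and expands at an exponential rate greater than $C$. The same holds for $E^s$ in reversed time.*

*Proof.* Choose finitely many disjoint compact transversal discs, with union of interiors $D$. We arrange that a compact set $D_0\subset D$ meets every orbit segment of some length $T_0$. Call a passage through $D$ a *hit*. Choose $\tau>0$ so that consecutive hits are at least $3\tau$ apart.

Fix a continuous function $\nu:D\to[0,\infty]$ that is smooth where finite, zero near $\partial D$, and infinite on $D_0$. A smooth bounded function $b\ge0$ on $D$ is a *$t$-truncation* if $b=\nu$ on $\{\nu\le t\}$ and $b\ge t$ elsewhere.

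At a hit $y$ we will apply $g(y)\Lambda_{b(y)}$, where $g$ is a compactly supported family of corrections over $D$. For a hit $y$ and a later hit $y'$, with intermediate hits $y_1,\dots,y_j$, put
$$W(y,y')=g(y_j)\Lambda_{b(y_j)}\cdots g(y_1)\Lambda_{b(y_1)}\,g(y).$$
Say that $W$ is *$a$-positive* if $\omega(DW\,u,s)\ge a\|DW\|$ at all points and for all $\sigma$. Lemma 3.4(3) implies the following.

> $(*)$ If $W_1,W_2$ are $a$-positive and $b$ is large in terms of $a$, then $W_2\Lambda_bW_1$ is $a^2/2$-positive.

We prove the next statement by induction on $i$.

> $(I_i)$ There are $g$ and $t_i,a_i>0$ such that, for every $t_i$-truncation $b$, the map $W(y,y')$ is $a_i$-positive whenever $\nu(y),\nu(y')\ge t_i$ and $y'$ follows $y$ within time $i\tau$.

The statement $(I_0)$ is vacuous, with $g=\mathrm{id}$. Assume $(I_i)$, and enlarge $t_i$ so that $(*)$ holds for $a=a_i$ and all $b\ge t_i$. Put $t_{i+1}=t_i+2$.

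Let $E$ be the set of hits $y$ which are followed, after a time in $[i\tau,(i+1)\tau]$, by a hit $y'$ such that
$$\nu(y),\nu(y')\ge t_i+1,\qquad\nu\le t_i+1\ \text{ at all intermediate hits}.$$
This set is compact, and $y'$ is determined by $y$.

Take a small open neighbourhood $Q$ of $E$ in $D$. On $Q$ the hit $y'$ continues smoothly and occurs before time $(i+2)\tau$. We also have $\nu>t_i$ at $y$ and $y'$, and $\nu<t_{i+1}$ at the intermediate hits. Thus $W=W(y,y')$ is a smooth family over $Q$, independent of the $t_{i+1}$-truncation $b$.

Let $R\subset Q$ be the closed set where either $y'$ occurs within time $i\tau$, or some intermediate hit has $\nu\ge t_i$. In the second case that hit splits the segment into two of length at most $i\tau$. By $(I_i)$ and $(*)$, we have $\omega(DW\,u,s)>0$ over $R$. The same holds at $\sigma=0$ by Lemma 3.4(2). At $\sigma=1$ the field $(W^{-1})_*s$ is rich.

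Since $\dim Q\le2d+8$, Proposition 3.3 gives corrections $c$, supported in $Q\setminus R$, with $\omega(D(Wc)u,s)>0$ over $E$. Replace $g$ by $gc$.

If $y\in\operatorname{supp}c$, no hit with $\nu\ge t_i$ follows $y$ within time $i\tau$. So the products covered by $(I_i)$ are unchanged. A pair $(y,y')$ in $(I_{i+1})$ now falls into one of three cases.

- Its duration is at most $i\tau$. Then $(I_i)$ applies.
- It has an intermediate hit with $\nu\ge t_i$. Then $(I_i)$ and $(*)$ apply.
- Otherwise $y\in E$, and $c$ is trivial at the intermediate hits. The new product is $Wc$, which is uniformly positive because $E$ is compact.

This proves $(I_{i+1})$.

Fix $i\ge T_0/\tau$ and put $a=a_i$. Let $b$ be a $t$-truncation with $t$ very large, and set $\sigma=1$. The maps $g(y)\Lambda_{b(y)}$ come with Hamiltonian isotopies that are smooth in $y$, trivial near $\partial D$, and periodic under one lattice. Let $H$ run these isotopies during the time $\tau$ after each hit, and vanish elsewhere.

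Along any orbit, the derivative on $TN$ is a product of factors $D\Lambda_b\,DW$, one for each passage through $D_0$. In each factor $b\ge t$ and $W$ is $a$-positive. For a vector $u+\xi$ with $|\xi|\le a/2$ we have
$$D\Lambda_b\,DW(u+\xi)=\Theta_b\|DW\|\,\big(a'u+o(1)\big),\qquad a'\ge a/2,$$
as $t\to\infty$. Also $\|DW\|\ge1$, since $DW$ is symplectic. So a fixed cone around $u$ is mapped into an arbitrarily narrow one and is expanded by an arbitrarily large factor, at least once in every time $T_0$. The cone criterion gives $E^u$.

For symplectic matrices, $\omega(u,DW^{-1}s)=\omega(DW\,u,s)$ and $D\Lambda_b^{-1}=\Theta_b(\Pi'+o(1))$. The same argument in reversed time gives $E^s$. ∎

### 3.5. A partially hyperbolic hypersurface

**Proposition 3.6.** *Some compact connected regular level in $\mathbb R^{2n}$ is partially hyperbolic, with $\dim E^u=\dim E^s=1$.*

*Proof.* Take $M$ as in Section 2.3, over $N_0=\Gamma\backslash G$, with projection $\pi:M\to N_0$. Put
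$$K_0=(\rho-2)^2+|z|^2-r^2,\qquad z\in\mathbb C^k.$$
For small $r$, the level $Y=K_0^{-1}(0)\cong P\times S^{2k}$ lies in the neighbourhood given by Lemma 2.2. The field $X_{K_0}$ projects to zero in $N_0$. Along $Y$, its linearized flow on $TM$ has norm at most $e^{C|t|}$ for some $C$.

Proposition 3.5 gives $N=\delta_m\Gamma\backslash G$ and $H$, which we extend to $N\times M$. Consider the vector field
$$Z_\infty(x,y)=\big(X_{H(\cdot,y)}(x),\,X_{K_0}(y)\big)$$
on $N\times M$. Over $N\times Y$, the line $E^u$ dominates both $TN/E^u$ and the quotient $TM$. The same holds for $E^s$ in reversed time. Hence $T(N\times M)$ has a partially hyperbolic splitting over $N\times Y$, with these lines as its strong bundles.

For $q$ a multiple of $m$, the map $\delta_q$ descends to $N_0\to N$. Define
$$K_q(y)=K_0(y)+q^{-4}\rho(y)\,H\big(\delta_q\pi(y),y\big).$$
Since $\|\delta_q\|=O(q^3)$, we have $K_q-K_0=O(q^{-1})$ in $C^1$ near $Y$. So the zero level $Y_q$ of $K_q$ near $Y$ is regular and $C^1$-close to $Y$.

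For a function $f$ on $N_0$, the Hamiltonian field of $f\circ\pi$ is $\rho^{-1}$ times the horizontal lift of $X_f$. Also $\delta_q^*\omega=q^4\omega$. Along an orbit $y(t)$ of $K_q$, the pair formed by $x=\delta_q\pi(y)$ and $y$ therefore satisfies
$$\begin{aligned}\dot x&=X_{H(\cdot,y)}(x)+q^{-4}\,\delta_q\,D\pi\,X_{\rho H(x,\cdot)}(y),\\ \dot y&=X_{K_0}(y)+q^{-4}X_{\rho H(x,\cdot)}(y)+\big(\delta_q^{-1}X_{H(\cdot,y)}(x)\big)^{\rm hor}.\end{aligned}$$
Here tangent vectors of $N$ and $N_0$ are identified with elements of $\mathfrak g$.

These formulas define a vector field $Z_q$ on all of $N\times M$. Since $\|\delta_q^{-1}\|=O(q^{-1})$, we have $Z_q\to Z_\infty$ in $C^1$ near $N\times Y$. The graph
$$\hat Y_q=\{(\delta_q\pi(y),y):y\in Y_q\}$$
is a compact $Z_q$-invariant manifold close to $N\times Y$. For large $q$, the bundle $T(N\times M)$ thus has a partially hyperbolic splitting over $\hat Y_q$, close to that of $Z_\infty$.

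It remains to show that the strong bundles are tangent to $\hat Y_q$. Given $\xi\in\mathfrak g$, the horizontal lift of $\delta_q^{-1}\xi$ has size $O(q^{-1})$ and is annihilated by $dK_0$. Adding a vector of size $O(q^{-2})$ in $\ker D\pi$ makes it tangent to $Y_q$. So $T\hat Y_q$ contains a vector $(\xi,O(q^{-1}))$ at every point.

In particular, $T\hat Y_q$ meets the stable and unstable cones non-trivially at every point. Being invariant, it contains both strong bundles. The splitting therefore restricts to $\hat Y_q\cong Y_q$. ∎

### 3.6. Accessibility

The next result adapts the argument of Dolgopyat–Wilkinson [DW]. Versions for flows appear in Fisher–Hasselblatt [FH]. We give a proof for a single energy level.

**Proposition 3.7.** *Let $Y=K^{-1}(0)$ be a compact connected regular level whose flow is partially hyperbolic with $\dim E^u=\dim E^s=1$. Arbitrarily $C^2$-close to $K$ there is a non-empty $C^2$-open set of smooth functions whose zero level near $Y$ is partially hyperbolic and accessible.*

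*Proof.* Use a metric in which $E^u$ expands by at least $e^{ct}$ in time $t\ge0$. The plane $E^u\oplus E^s$ is symplectic and $\omega$-orthogonal to $E^c$. Each $y\in Y$ is therefore the centre of a Darboux flow box $(t,K,x_u,x_s,z)$, $|t|\le2t_0$, with uniform bounds. We arrange that at $y$ the unit vector $\partial_{x_u}$ spans $E^u$, the vector $\partial_{x_s}$ spans $E^s$, and $E^c$ is the $(t,z)$-space.

We choose constants in the order $C_0,\varepsilon,T,L,\eta,\delta$. The constants $C_0,T,L$ are large and the others are small. Let $D_y$ be the disc of radius $C_0\delta$ in $\{t=K=0\}$.

**Step 1: choosing discs.** Say that $y'$ is *$(\tau,l,r)$-near* $y$ if, within time $\pm\tau$, its orbit meets the set
$$\{t=0,\ |x_u|\le l\delta,\ |(x_s,z)|\le r\delta\}$$
in the chart of $y$. Rescale the transition maps between charts by $\delta^{-1}$. As $\delta\to0$ they approach affine maps whose linear parts preserve the $x_u$-axis and the $(x_s,z)$-space. These linear parts are bounded in terms of the transition time. So nearness is symmetric and transitive, up to constants depending only on the times involved.

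Take a maximal finite set $\mathcal X\subset Y$ such that:

- **(a)** no point of $\mathcal X$ is $(t_0,L,1)$-near another;
- **(b)** the discs $D_x$, $x\in\mathcal X$, are disjoint, and no orbit returns to their union within time $T+t_0$.

We claim that every $y\in Y$ is $(2t_0,C_1L,C_1)$-near a point of $\mathcal X$, with $C_1$ independent of $C_0,T,L$. Otherwise each of the $L$ points $y_j$ with $x_u=j\delta$, $1\le j\le L$, on the $x_u$-axis of $y$ could be added without violating (a). We count those that violate (b). Below, $C'$ denotes constants independent of $L$.

The orbit of $y$ has at most $C'$ close returns within time $T+2t_0$. Each expands the $x_u$-axis by a factor bounded away from one. So each causes a self-return of $D_{y_j}$ for at most $C'$ values of $j$.

A point of $\mathcal X$ in conflict with some $y_j$ is $(T+2t_0,C'L,C')$-near $y$. By (a) and the pigeonhole principle, there are at most $C'$ such points. Each excludes at most $C'$ values of $j$.

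For large $L$ some $y_j$ survives, which contradicts maximality. This proves the claim.

**Step 2: perturbing.** Put $B=C_1+4$, and let $e_1,\dots,e_{2n-3}$ be the coordinate basis of the $(t,z)$-space. Choose compactly supported functions $S_0,S_1$ of $x=(x_u,x_s,z)$ so that the field $V=X_{S_0}+S_1\partial_t$ has the following form wherever all $|z_i|\le2B$:

- it equals $e_j$ when $(x_u,x_s)$ is within $\frac12$ of $(3j,3j)$;
- it vanishes when $(x_u,x_s)$ is at distance more than $1$ from all these points.

Cut-offs of linear functions of $z$, and of a constant, achieve this. Take $C_0$ so large that these supports and all the paths in Step 3 lie well within radius $C_0$.

In the box of each point of $\mathcal X$, add to $K$ the function
$$\eta\,\delta^2\,\psi(t)\,\psi_1(K/\delta)\,\big(S_0(x/\delta)+(K/\delta)S_1(x/\delta)\big).$$
Here $\psi$ has integral one and support in $(-t_0,-t_0/2)$, and $\psi_1$ is a cut-off equal to one near zero. This perturbation is $O(\eta)$ in $C^2$. For small $\delta$, the new strong bundles are therefore within $O(\eta)$ of the old ones.

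Use the rescaled coordinates $(t,x)/\delta$. Passage through a box changes by the map $\mathrm{id}+\eta V+O(\eta^2)+o(1)$ in $C^1$, where $o(1)$ refers to $\delta\to0$. By (b), the orbit is unperturbed for a time $T$ before and after this passage. Domination shrinks the error in $E^u$ at the entrance, and in $E^s$ at the exit, by a factor tending to zero as $T\to\infty$.

Consequently, near $t=0$ and within rescaled radius $C_0$, the new bundles are spanned by continuous vector fields
$$\partial_{x_u}+\eta\,\partial_{x_u}V+O(\varepsilon\eta)\qquad\text{and}\qquad\partial_{x_s}+O(\varepsilon\eta).\tag{3.4}$$

**Step 3: an open accessibility class.** Start near $(x_u,x_s)=0$, and follow the fields (3.4) around the square with opposite corner $(3j,3j)$. Along an unstable side, the extra displacement is $\eta$ times the change in $V$, up to $O(\varepsilon\eta)$. Only the far corner has $V\ne0$. So the total displacement is $\pm\eta e_j+O(\varepsilon\eta)$, where the sign depends on the direction of travel. A proportionally shrunken square gives a displacement $O(\eta)$.

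Given $\tau\in[-B,B]^{2n-1}$, start at the origin. For each $j\le2n-3$ in turn, run $\lfloor|\tau_j|/\eta\rfloor$ squares with the sign of $\tau_j$, followed by one square shrunk by the fractional part of $|\tau_j|/\eta$. Then follow the two fields (3.4) for the times given by the last two coordinates of $\tau$.

The endpoint depends continuously on $\tau$ and equals $\tau+O(\varepsilon)$. By a degree argument, one accessibility class contains the cube $[-B+1,B-1]^{2n-1}$. A class with non-empty interior is open, by continuity of holonomy.

**Step 4: conclusion.** Over bounded times, perturbed and unperturbed orbits differ by $O(\eta\delta)$. By Step 1, every orbit of the new flow therefore passes through a point, in the rescaled chart of some element of $\mathcal X$, with $|x_u|\le C_1L+1$ and all other coordinates at most $C_1+1$ in absolute value. If $\eta L$ is small, the unstable leaf of this point enters the cube from Step 3.

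The flow permutes accessibility classes, so every class is open. Since the level is connected, there is only one class. All the estimates on the flow and its strong bundles survive a further sufficiently $C^2$-small change of the function. This gives the required open set. ∎

### 3.7. Proofs of Theorem 1.3 and Corollary 1.4

The level in Proposition 3.6 is a closed connected hypersurface, so it bounds a compact domain in $\mathbb R^{2n}$. After a change of sign if necessary, its defining function extends to a proper function with no other zeros. Proposition 3.7 now gives Theorem 1.3.

For Corollary 1.4, rescale the level into a Darboux ball. Every closed orbit has a multiplier of modulus greater than one, coming from $E^u$. This gives item 2, and Pesin's entropy formula gives item 3.

Item 1 follows from the argument of Burns–Dolgopyat–Pesin [BDP]. Fix an open ball $B$ in the level. Call a point *good* if almost every nearby point has an orbit meeting $B$. Points of $B$ are good.

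By Poincaré recurrence, almost every orbit that meets $B$ returns to a compact subset of $B$ at arbitrarily large positive and negative times. All points on the stable and unstable leaves of such an orbit then also visit $B$. By absolute continuity, goodness propagates along strong leaves, and by accessibility every point is good. Letting $B$ run over a countable base proves item 1. ∎

## 4. Further questions

The bound $n\ge70$ comes from the Lie algebra in Lemma 2.1 and the embedding in Lemma 2.2, and we do not expect it to be sharp. Our levels are diffeomorphic to $P\times S^{2k}$, so they are not spheres. The construction does not address the existence of Anosov levels for $n\ge3$.

**Question 4.1.** Is there a partially hyperbolic closed hypersurface in $\mathbb R^6$? Is there a star-shaped one in some dimension?

We have not proved ergodicity. The theorem of Burns–Wilkinson [BW] derives it from accessibility under a centre bunching hypothesis, which our construction does not supply. Pugh and Shub conjectured that accessibility alone suffices, and the introduction of [Dic] reports recent announcements on their conjectures. That implication, for smooth volume-preserving diffeomorphisms, would make every level in Theorem 1.3 ergodic. Boltzmann's ergodic hypothesis would then hold on an interval of energies for an open set of Hamiltonians on $\mathbb R^{2n}$.
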